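\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\NC}{\mathsf{NC}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\K}{\mathcal{K}}

\title{Noncrossing partitions and shortest braids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a shortest word for a braid in the band generators of Birman, Ko and Lee can be found in time polynomial in both the number of strands and the length of the input. The proof shows that a word which is not geodesic can always be shortened by displacing each of its prefixes by a noncrossing partition. In particular, every braid group has a regular language of geodesics and a rational growth series in the band generators.
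\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Place $n\geq 2$ points in convex position in a disc, numbered counterclockwise, and let $B_n$ be their braid group. For $i<j$, the \emph{band generator} $a_{ij}$ is the counterclockwise half twist along the segment from $i$ to $j$. A \emph{letter} is a band generator or its inverse. We write $|g|$ for the least number of letters in a word for $g\in B_n$, and call a word \emph{geodesic} if no shorter word represents the same braid.

The main result solves the shortest word problem for these generators.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm which, given $n$ and a word of length $\ell$ in the letters of $B_n$, returns a geodesic word for the same braid in time polynomial in $n$ and $\ell$.
\end{theorem}

The same method describes the set of all geodesics.

\begin{theorem}\label{thm:growth}
For every $n$, the geodesic words of $B_n$ form a regular language, and the growth series $\sum_{g\in B_n}q^{|g|}$ is a rational function.
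\end{theorem}

The shortest word problem in band generators was solved for three strands by Xu~\cite{Xu} and for four strands by Kang, Ko and Lee~\cite{KKL}. We know of no earlier polynomial algorithm for any fixed $n\geq5$. For Artin's generators the answer is very different: Paterson and Razborov showed that recognizing geodesics is co-NP-complete when $n$ is part of the input~\cite{PR}. On the side of growth, Fromentin conjectured from computer experiments that the series of Theorem~\ref{thm:growth} is rational for $n=4$~\cite{Fro}. Regularity of geodesics was known for the much larger generating set consisting of all simple braids~\cite{CM,Holt}, whose word length can be read from the Garside normal form.

The band generators are the atoms of the dual braid monoid~\cite{BKL,Bes}, whose simple elements are indexed by noncrossing partitions. Gobet and Williams studied standard words for these partitions, and the Bruhat order that the words define, in order to compare the dual and classical descriptions of braids in the Temperley--Lieb algebra~\cite{GW}. Here the noncrossing partitions are used to find shortest words for arbitrary braids. As in their paper, it is convenient to thicken a partition to a noncrossing matching.

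Sections~\ref{sec:nc} and~\ref{sec:surfaces} attach to each word a graph of noncrossing partitions and a surface. The surface is Bennequin's~\cite{Ben}. In Section~\ref{sec:geodesics} we show that the graph detects whether the word is geodesic, and deduce Theorem~\ref{thm:growth}. The argument adapts the classical cutting and pasting of Seifert surfaces~\cite{Thu,Gab,ST}.

The graph has exponentially many vertices as a function of $n$. In Section~\ref{sec:ranks} we compute its distances as ranks of small matrices in noncommuting variables, and prove Theorem~\ref{thm:main}. This uses two substantial results: the homological criterion of Friedl and Kim for a sutured manifold to be taut~\cite{FK} (see~\cite{Her} for an $\ell^2$ version), and the polynomial algorithms for noncommutative rank~\cite{GGOW,IQS}. Section~\ref{sec:extensions} treats shortest words in a conjugacy class.

\section{Noncrossing Partitions}\label{sec:nc}

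In this section we describe noncrossing partitions first as braids and then as systems of arcs.

\subsection{Algebraic Noncrossing Partitions}

A noncrossing partition of the $n$ points defines a \emph{simple braid}, which moves every point counterclockwise to the next vertex of the convex hull of its block. Let $\NC_n\subset B_n$ be the set of simple braids. It contains $1$, the band generators, and the braid $\delta$ of the partition with one block. We use the following standard facts~\cite{BKL}.

\begin{itemize}
\item If $x$ is simple, then $|x|\leq n-1$, and $x^{-1}\delta$ and $\delta x^{-1}$ are simple.
\item Conjugation by $\delta$ permutes the letters.
\item If $b$ is a letter, then $|gb|=|g|\pm1$ and $|bg|=|g|\pm1$, since the exponent sum determines the parity of the length.
\end{itemize}

\begin{definition}
Let $w=w_1\cdots w_\ell$ be a word. The directed graph $G(w)$ has vertices $(k,x)$ with $0\leq k\leq\ell$ and $x\in\NC_n$, and two kinds of edges:
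\begin{itemize}
\item an edge $(k,x)\to(k,xb)$ of cost $1$, for each letter $b$ such that $xb$ is simple;
\item an edge $(k-1,x)\to(k,w_k^{-1}x)$ of cost $0$, whenever $w_k^{-1}x$ is simple.
\end{itemize}
Let $c_w(x,y)$ be the least cost of a path from $(0,x)$ to $(\ell,y)$.
\end{definition}

The vertex $(k,x)$ stands for the braid $w_1\cdots w_kx$. An edge of cost $0$ does not change this braid, and an edge of cost $1$ multiplies it by a letter. A path from $(0,x)$ to $(\ell,y)$ therefore spells a word for $x^{-1}wy$, so that
\begin{equation}\label{eq:easy}
|x^{-1}wy|\leq c_w(x,y).
\end{equation}

\begin{example}
Let $n=4$ and $w=a_{12}^{-1}a_{34}^{-1}a_{23}a_{14}$. The path
\begin{align*}
(0,1)&\to(1,a_{12})\to(2,a_{12}a_{34})\to(2,\delta)\\
&\to(2,a_{23}a_{14})\to(3,a_{14})\to(4,1)
\end{align*}
has cost $2$, so $w$ is not geodesic.
\end{example}

\subsection{Topological Noncrossing Partitions}

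Let $D$ be the disc with a small open \emph{hole} removed around each of the $n$ points. Mark points $q_1,\dots,q_n$ on the outer circle, with $q_m$ next to the $m$th hole, and let $J_m$ be the open segment of the circle from $q_m$ to $q_{m+1}$ (indices modulo $n$).

A \emph{fan} is a system of $n$ disjoint arcs in $D$, the $m$th joining $q_m$ to a hole, with every hole used once. Fans are taken up to isotopies that may slide the ends around the holes. The \emph{positive side} of the $m$th arc is the one facing $J_m$. If $A$ is the fan of radial arcs, then $g\mapsto gA$ is a bijection from $B_n$ to the set of fans.

Cutting $D$ along a fan gives a disc. For each $m$ in turn, its boundary follows the negative side of the $m$th arc, a hole, the positive side of that arc, and $J_m$. A \emph{positive chord} $ij$ is an arc in this disc joining the positive sides of the $i$th and $j$th arcs, with $i\neq j$. It is unique up to isotopy, and negative chords are defined likewise. A \emph{matching} is a system of $n$ disjoint arcs in the disc which pairs the holes with the segments $J_m$. Sliding the end in $J_m$ back to $q_m$ turns a matching into a fan.

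\begin{lemma}\label{lem:fans}
Surgery on the fan $gA$ along the positive or negative chord $ij$ gives the fan $ga_{ij}A$ or $ga_{ij}^{-1}A$, respectively. The matchings in the complement of $gA$ are the fans $gxA$ with $x\in\NC_n$.
\end{lemma}

\begin{proof}
We may assume $g=1$. The half twist $a_{ij}^{\pm1}$ drags the $i$th and $j$th radial arcs along opposite sides of the segment from $i$ to $j$, which is the stated surgery. Matchings are noncrossing matchings of $2n$ points on a circle, so each one is the boundary of a unique thickened noncrossing partition. Rotating the blocks of this partition drags the radial arcs onto that boundary.
\end{proof}

We label a matching by the simple braid $x$ of Lemma~\ref{lem:fans}. Pushing a fan to its positive side gives the matching $1$, and pushing it to its negative side gives the matching $\delta$.

\section{Surfaces}\label{sec:surfaces}

In this section we pass from words to surfaces, and from surfaces back to paths in $G(w)$.

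Let $M=D\times[0,1]$, and call the second coordinate \emph{time}. A \emph{surface} is compact, cooriented and properly embedded, and has no closed components. Its \emph{cost} is $n-\chi$. Whenever an operation creates closed components, we discard them. This does not raise the cost unless one of them is a sphere. In particular, compressing a surface along a circle never raises its cost, and lowers it if the circle bounds no disc in the surface.

\subsection{From Words to Surfaces}

Fix a word $w=w_1\cdots w_\ell$. Start with the fan $A$ at time $0$ and perform the surgeries given by $w_1,\dots,w_\ell$ one after another. This traces out a surface $S\subset M$ with $\ell$ saddles, so $\cost(S)=\ell$.

Let $N$ be $M$ cut along $S$, and let $S^+\subset\partial N$ be the copy of $S$ on its positive side. The slices of $N$ at times $0$ and $1$ are discs, which we call the \emph{bottom} and the \emph{top}.

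Let $X$ consist of a forest of disjoint positive chords in the bottom and another such forest in the top. The components of the two forests are the blocks of two noncrossing partitions $x$ and $y$, and every pair $(x,y)$ arises in this way. Let $R_X$ be a regular neighbourhood of $S^+\cup X$ in $\partial N$, and coorient its boundary outwards. Then $\partial R_X$ consists of
\begin{itemize}
\item the matching $x$ in the bottom and the matching $y$ in the top;
\item one vertical segment in each strip $J_m\times[0,1]$;
\item one arc, parallel to $S$, on the vertical wall of each hole.
\end{itemize}
Up to isotopy in $\partial M\setminus\partial S$, it depends only on $x$ and $y$.

\begin{definition}
An \emph{$(x,y)$-surface} is a surface in $M$ with this cooriented boundary. It is allowed to cross $S$ in the interior of $M$.
\end{definition}

Pushing $R_X$ into the interior of $N$ gives an $(x,y)$-surface of cost $\ell+|X|$, where $|X|$ is the number of chords. Pushing $S$ to its positive or negative side gives a $(1,1)$-surface or a $(\delta,\delta)$-surface.

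\begin{lemma}\label{lem:exist}
There is an $(x,y)$-surface of cost $|x^{-1}wy|$.
\end{lemma}

\begin{proof}
Start with the fan $xA$ and perform the surgeries given by a geodesic word for $x^{-1}wy$. This ends at the fan $wyA$. After an isotopy, the resulting surface has the required boundary, except that its arcs on the walls of the holes might wind around them a different number of times. Both its boundary and $\partial R_X$ are null-homologous in $M$, while the circles around the holes are independent in $H_1(M)$. So the winding numbers agree.
\end{proof}

\subsection{From Surfaces to Paths}

\begin{lemma}\label{lem:read}
If $T$ is an $(x,y)$-surface disjoint from $S$, then $c_w(x,y)\leq\cost(T)$.
\end{lemma}

\begin{proof}
Make time a Morse function on $T$, with critical times that are distinct from each other and from those of $S$. By the coorientations, each arc in a regular slice of $T$ joins a hole to the outer circle. These arcs form a matching in the complement of the slice of $S$, and so define a vertex of $G(w)$. Any circles in the slice bound discs that miss the arcs.

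At a saddle of $S$, the fan of $T$ does not change, and the vertex moves along an edge of cost $0$. At a saddle of $T$ between two different arcs, it moves along an edge of cost $1$, by Lemma~\ref{lem:fans}. The other critical points of $T$ only create, destroy, split or merge circles, or join a circle to an arc or split one from it. None of these changes the vertex.

Now $\cost(T)$ is the number of saddles minus the number of local extrema. It therefore suffices to show that there are at least as many saddles involving a circle as there are extrema. Form the graph whose edges are the one-parameter families of circles. Its vertices are the extrema (degree $1$), the saddles between a circle and an arc (degree $1$), and the saddles involving only circles (degree $3$). Suppose a component has $e$, $a$ and $s$ vertices of these three kinds. Connectedness gives $e+a\leq s+2$. Also $a\geq1$, because $T$ has no closed component. Hence $e\leq s+a$.
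\end{proof}

\section{Geodesics}\label{sec:geodesics}

In this section we prove that $G(w)$ detects geodesics, and derive Theorem~\ref{thm:growth}.

\subsection{Disjoint Surfaces}

\begin{theorem}\label{thm:local}
A word $w$ of length $\ell$ is geodesic if and only if
\begin{equation}\label{eq:test}
c_w(1,1)\geq\ell\quad\text{and}\quad c_w(\delta,\delta)\geq\ell.
\end{equation}
In that case, for all $x,y\in\NC_n$, the length $|x^{-1}wy|$ equals $c_w(x,y)$, and it also equals the least cost of an $(x,y)$-surface disjoint from $S$.
\end{theorem}

\begin{proof}
A geodesic word satisfies~\eqref{eq:test} by~\eqref{eq:easy}, since $|\delta^{-1}w\delta|=|w|$. Conversely, assume~\eqref{eq:test}. By Lemma~\ref{lem:read}:
\begin{equation}\label{eq:hyp}
\text{every $(1,1)$- or $(\delta,\delta)$-surface disjoint from $S$ has cost at least $\ell$.}
\end{equation}
Among the $(x,y)$-surfaces of least cost that are transverse to $S$, choose one, $T$, for which $S\cap T$ has the fewest circles. We claim that $S\cap T$ is empty. Given this, Lemmas~\ref{lem:exist} and~\ref{lem:read} yield
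\[c_w(x,y)\leq\cost(T)\leq|x^{-1}wy|,\]
and~\eqref{eq:easy} turns these into equalities. The case $x=y=1$ then shows that $w$ is geodesic.

\emph{Step 1: no circle of $S\cap T$ bounds a disc in $S$ or in $T$.} If one bounds a disc in $S$, take an innermost such disc and compress $T$ along it. This removes a circle without raising the cost, contrary to the choice of $T$. If one bounds a disc in $T$, again take an innermost one. Its interior misses $S$, and we have just seen that its boundary bounds no disc in $S$. Push $S$ to the side on which the disc lies, and compress. The result contradicts~\eqref{eq:hyp}.

\emph{Step 2: a height function.} On $\partial M\setminus(\partial S\cup\partial T)$, let $h$ be $0$ inside $R_X$ and $1$ outside. Then $h$ increases by $1$ on crossing $T$ positively and decreases by $1$ on crossing $S$ positively. Every loop in $M$ is homotopic into $\partial M$, so these two rules extend $h$ to a locally constant function on $M\setminus(S\cup T)$. Around a circle of $S\cap T$, the four quadrants have heights $m,m-1,m-2,m-1$ for some $m$.

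\emph{Step 3: an exchange.} Suppose that $S\cap T$ is not empty, and let $m$ be the largest height of a quadrant. Assume first that $m\geq2$. The closure $Z$ of $\{h\geq m\}$ then misses $\partial M$. Its frontier is a union $S_Z\cup T_Z$ of pieces of $S$ and $T$, meeting along at least one circle. The region $Z$ lies on the negative side of $S_Z$ and on the positive side of $T_Z$, and occupies one quadrant at each such circle. Set
\[S'=(S\setminus S_Z)\cup T_Z,\qquad T'=(T\setminus T_Z)\cup S_Z.\]
Then $\chi(S')+\chi(T')=\chi(S)+\chi(T)$. Neither has a sphere component, because an innermost piece of such a sphere would be a disc excluded by Step~1.

Pushing $S'$ to its negative side gives a $(\delta,\delta)$-surface disjoint from $S$. So $\cost(S')\geq\ell$ by~\eqref{eq:hyp}, and hence $\cost(T')\leq\cost(T)$. Pushing $S_Z$ to its positive side makes $T'$ an $(x,y)$-surface that meets $S$ in fewer circles than $T$ does. This is a contradiction.

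If $m\leq1$, then the least height $m'$ of a quadrant is at most $-1$. Apply the same exchange to $\{h\leq m'\}$, with the two sides interchanged, so that $S'$ becomes a $(1,1)$-surface.
\end{proof}

\subsection{Growth}

A finite symmetric generating set has the \emph{falsification by fellow traveller property} if there is a constant $K$ with the following property. Every non-geodesic word has a shorter word for the same element, such that the two paths in the Cayley graph can be traversed simultaneously, with pauses allowed, while staying within distance $K$. Neumann and Shapiro proved that this property makes the language of geodesics regular and the growth series rational~\cite[Section 4]{NS}.

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Let $w$ be a non-geodesic word of length $\ell$. By Theorem~\ref{thm:local}, there is a path of cost less than $\ell$ from $(0,y)$ to $(\ell,y)$, with $y=1$ or $y=\delta$. Send each vertex $(k,x)$ of this path to the braid $w_1\cdots w_k\,xy^{-1}$. Since conjugation by $y$ permutes the letters, this gives a path of length less than $\ell$ from $1$ to $w$ in the Cayley graph. The index $k$ never decreases along it, and $|xy^{-1}|\leq n-1$. So the falsification by fellow traveller property holds.
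\end{proof}

For fixed $n$, the graph $G(w)$ has size $O(\ell)$. Repeatedly searching it for a cheaper path therefore finds a geodesic word in time $O(\ell^2)$, with a constant that is exponential in $n$.

\section{Ranks}\label{sec:ranks}

In this section we compute $|x^{-1}wy|$ without searching $G(w)$. We define two matroids on a set of chords, one from surfaces and one from linear algebra, and show that they agree. Until Section~\ref{sec:algorithm}, the word $w$ is assumed to be geodesic.

\subsection{A Matroid from Surfaces}

Fix a spanning tree of disjoint positive chords in the bottom and another in the top. Let $E$ be the set of all their $2(n-1)$ chords. For $X\subseteq E$, with associated partitions $x$ and $y$, put
\[c(X)=|x^{-1}wy|,\qquad r(X)=\tfrac12\bigl(c(X)+|X|-\ell\bigr).\]
By Theorem~\ref{thm:local}, $c(X)$ is the least cost of a surface in $N$ with boundary $\partial R_X$.

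Every such surface $T$ is the frontier of a region $B\subseteq N$ with $B\cap\partial N=R_X$. Indeed, every loop in $N$ is homotopic into $\partial N$ (as $N$ is a handlebody; see Section~\ref{sec:system}), so signed crossings of $T$ define a locally constant function on $N\setminus T$. It takes only two values, because every component of $N\setminus T$ meets $\partial N$.

\begin{proposition}\label{prop:matroid}
The function $r$ is the rank function of a matroid of rank $n-1$ on $E$. A set $X$ is independent if and only if $R_X$ has least cost among the surfaces in $N$ with its boundary.
\end{proposition}

\begin{proof}
We have $c(\emptyset)=\ell$ and $c(E)=|\delta^{-1}w\delta|=\ell$, so $r(\emptyset)=0$ and $r(E)=n-1$. Adding a chord to $X$ multiplies $x$ or $y$ by a letter. It therefore changes $c$ by $\pm1$, and increases $r$ by $0$ or $1$. Moreover $r(X)=|X|$ says that $c(X)=\ell+|X|=\cost(R_X)$. It remains to prove that
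\[c(X\cap Y)+c(X\cup Y)\leq c(X)+c(Y).\]

Take the neighbourhood $R_X$ thinner than $R_Y$. Their boundaries are then transverse, and $R_X\cap R_Y$ and $R_X\cup R_Y$ are isotopic to $R_{X\cap Y}$ and $R_{X\cup Y}$. Choose transverse surfaces $T_X,T_Y$ of least cost with these boundaries, meeting in as few circles as possible. No such circle bounds a disc in either surface, since we could compress the other along an innermost one.

Let $B_X,B_Y$ be the regions that they cut off. The frontiers of $B_X\cap B_Y$ and $B_X\cup B_Y$ are obtained by cutting $T_X$ and $T_Y$ along their intersection and regluing. They have the same total Euler characteristic as $T_X$ and $T_Y$, and no sphere components, as in Step~3 above. Their boundaries are those of $R_{X\cap Y}$ and $R_{X\cup Y}$, which proves the inequality.
\end{proof}

\subsection{A Linear System}\label{sec:system}

Let $\K$ be the free skew field over $\mathbb{Q}$ on variables $z_1,\dots,z_\ell$. For $i<j$, let $\varepsilon_{ij}$ be the row vector of length $n$ with $1$ in position $i$, $-1$ in position $j$, and $0$ elsewhere.

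\begin{definition}
The system $\Sigma_X$ has unknowns $t_1,\dots,t_\ell$ and $t_e$ for $e\in X$. Its equations are produced by the following procedure, starting from the row vector $v=0$.
\begin{enumerate}
\item Add $t_e\varepsilon_e$ to $v$ for each bottom chord $e\in X$.
\item For $k=1,\dots,\ell$, with $w_k=a_{ij}^{\pm1}$, do the following in order:
\begin{itemize}
\item if the sign is $+$, add $t_k\varepsilon_{ij}$ to $v$;
\item impose the equation $v_i+\cdots+v_{j-1}=0$;
\item multiply $v_i,\dots,v_{j-1}$ on the right by $z_k$;
\item if the sign is $-$, add $t_k\varepsilon_{ij}$ to $v$.
\end{itemize}
\item Add $t_e\varepsilon_e$ to $v$ for each top chord $e\in X$, and impose $v=0$.
\end{enumerate}
Let $\nu(X)$ be the dimension of the left $\K$-vector space of solutions.
\end{definition}

If the intermediate values of $v$ are included among the unknowns, then $\Sigma_X$ is given by a matrix of size $O(n(\ell+1))$ with entries in $\{0,\pm1,\pm z_k\}$. We need two facts about such matrices~\cite{GGOW,IQS}.

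\begin{itemize}
\item Their rank over $\K$ can be computed in deterministic polynomial time.
\item Their rows are independent over $\K$ if and only if they are independent after substituting, for some $d$, suitable $d\times d$ complex matrices for the $z_k$. By continuity these can be taken invertible.
\end{itemize}

To interpret the system, we describe $N$. Between saddles of $S$, its slices are discs. At the $k$th saddle, with $w_k=a_{ij}^{\pm1}$, the slice consists of two discs: an \emph{inner} one that meets $J_i,\dots,J_{j-1}$, and an \emph{outer} one that meets the other segments. Hence $N$ is a handlebody of genus $\ell$. It is homotopy equivalent to the graph with vertices $0,\dots,\ell$ and two edges, inner and outer, from $k-1$ to $k$. A $d$-dimensional local system $\alpha$ on $N$ is given by the identity on the outer edges and by arbitrary invertible matrices $z_k$ on the inner ones.

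Let $Q\subset R_X$ consist of $n$ points of the bottom, one in each segment $J_m$.

\begin{lemma}\label{lem:homology}
After substituting the matrices of $\alpha$ for the $z_k$, the solutions of $\Sigma_X$ form the kernel of $H_1(R_X,Q;\alpha)\to H_1(N,Q;\alpha)$.
\end{lemma}

\begin{proof}
The surface $R_X$ retracts onto a ladder. Its $n$ uprights rise from $Q$ through the strips $J_m\times[0,1]$. It has one rung for each chord of $X$, lying in the bottom or the top, and one for each letter $w_k=a_{ij}^{\pm1}$, joining uprights $i$ and $j$. At a saddle along a positive chord, the positive side of $S$ faces earlier times. So the rung of $w_k$ lies in a slice just before the $k$th saddle if the sign is $+$, and just after it if the sign is $-$.

A relative cycle consists of coefficients $t$ on the rungs and a vector $v$ of coefficients on the uprights. The vector changes by $t\varepsilon_{ij}$ at a rung, is transported by $z_k$ on the uprights that pass through the $k$th inner disc, and vanishes at the upper end. The cycle maps to zero exactly when it has no boundary in $Q$ and has total coefficient zero on every edge of the graph. The first condition says that $v$ starts at $0$. The conditions for the inner edges are the equations in part~(2) of the definition. Those for the outer edges follow, because the coordinates of $v$ then sum to zero at every stage.
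\end{proof}

\subsection{Equivalence}

We use one direction of the theorem of Friedl and Kim. Recall that the Thurston complexity of a compact oriented surface is the sum of $-\chi$ over its components with $\chi<0$.

\begin{theorem}[{\cite[Theorem 1.1]{FK}}]\label{thm:FK}
Let $N$ be a compact, connected, oriented, irreducible $3$-manifold other than a ball or a solid torus. Let its boundary be divided by a union of annuli $\gamma$ into surfaces $R_-$ and $R_+$ with $\chi(R_-)=\chi(R_+)$. Suppose that this sutured manifold is taut: $R_-$ and $R_+$ are incompressible and minimize Thurston complexity in their class in $H_2(N,\gamma)$. Then $H_1(N,R_-;\alpha)=0$ for some unitary local system $\alpha$ of finite positive dimension.
\end{theorem}

\begin{proposition}\label{prop:equal}
A set $X\subseteq E$ is independent if and only if $\nu(X)=0$.
\end{proposition}

\begin{proof}
Suppose first that $\nu(X)=0$. By Lemma~\ref{lem:homology}, there is a local system $\alpha$, of some dimension $d$, for which $H_1(R_X,Q;\alpha)\to H_1(N,Q;\alpha)$ is injective. Let $T$ be a surface in $N$ with boundary $\partial R_X$, and let $B$ be the region between $R_X$ and $T$. Then $H_1(R_X,Q;\alpha)$ also injects into $H_1(B,Q;\alpha)$.

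We compute both dimensions. Every component of $N\setminus B$ meets $\partial N$, so $H_3(N,B;\alpha)=0$. Since $H_2(N;\alpha)=0$, it follows that $H_2(B;\alpha)=0$. Every component of $R_X$ and of $B$ meets $Q$. Hence both pairs have homology only in degree $1$, and
\[d\,(n-\chi(R_X))\leq d\,(n-\chi(B)).\]
As $2\chi(B)=\chi(R_X)+\chi(T)$, this gives $\chi(T)\leq\chi(R_X)$. So $X$ is independent, by Proposition~\ref{prop:matroid}.

For the converse we may assume that $X$ is a basis, since a solution for a subset extends by zero. Let $\gamma$ be a collar of $\partial R_X$, let $R_-=R_X$, and let $R_+$ be the rest of $\partial N$. Since $|X|=n-1$ and $\chi(\partial N)=2-2\ell$, we have $\chi(R_-)=\chi(R_+)=1-\ell$. Thus both surfaces have least cost for their boundary, and so both are incompressible.

If $\ell=0$, then $N$ is a ball and $R_-$ is a disc, so $H_1(N,R_-)=0$. Let $\ell\geq1$. A disc component of $R_\pm$ would, by incompressibility, be adjacent to another disc component, making $\partial N$ a sphere. So there is none, and the Thurston complexity of $R_\pm$ is $-\chi(R_\pm)$. If $\ell=1$, then $N$ is a solid torus and $R_-$ is a union of incompressible annuli. A generic character makes both acyclic, so again $H_1(N,R_-;\alpha)=0$.

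Now let $\ell\geq2$, and let $F$ be an oriented surface in the class of $R_-$ in $H_2(N,\gamma)$. Cap off those boundary circles that are trivial in $\gamma$, and join adjacent oppositely oriented ones by annuli. This does not increase Thurston complexity, and it leaves one circle in each annulus of $\gamma$. After discarding closed components we have a surface with boundary $\partial R_X$, so the complexity of $F$ is at least $-\chi(R_-)$. Hence the sutured manifold is taut, and Theorem~\ref{thm:FK} gives $\alpha$ with $H_1(N,R_-;\alpha)=0$.

In every case $\chi(N,R_-)=0$, and the pair has no homology in degrees $0$ and $3$. So $H_2(N,R_-;\alpha)=0$ as well. The map of Lemma~\ref{lem:homology} is therefore injective, and $\nu(X)=0$.
\end{proof}

\begin{theorem}\label{thm:formula}
Let $w$ be a geodesic word of length $\ell$, and let $x,y\in\NC_n$. Let $X$ consist of a path through each block of $x$ in the bottom and a path through each block of $y$ in the top, each visiting its block in increasing order. Then
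\[|x^{-1}wy|=\ell+|X|-2\nu(X).\]
In particular, this length can be computed in time polynomial in $n$ and $\ell$.
\end{theorem}

\begin{proof}
Adding sides of the $n$-gon extends each forest to a noncrossing spanning tree, so we may assume $X\subseteq E$. Each unknown of $\Sigma_E$ has a vector of coefficients in the equations, and the solutions of $\Sigma_X$ are the linear relations among the vectors of its unknowns. The vectors of $t_1,\dots,t_\ell$ are independent, since $\nu(\emptyset)=0$. Hence $|X|-\nu(X)$ is the largest size of a subset $Y\subseteq X$ with $\nu(Y)=0$. By Proposition~\ref{prop:equal}, this is $r(X)$. Now use the definition of $r$.
\end{proof}

\begin{example}
If $w$ is empty, then $\nu(X)$ is the number of independent cycles in the union of the two forests. This recovers a known formula for distances in the Hasse diagram of the noncrossing partition lattice; see~\cite{GNP}.

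For a case with a variable, take $n=4$, $w=a_{24}$ and $x=a_{13}$. After part~(2) of the procedure, $v=(t,tz_1,-tz_1,-t)$. The top chords $14$ and $23$ can cancel this vector, so $\nu=1$ for $y=a_{14}a_{23}$. Thus $|x^{-1}wy|=1+3-2=2$, in agreement with the relation $a_{24}a_{14}a_{23}=\delta$.
\end{example}

\subsection{The Algorithm}\label{sec:algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Read the input from right to left, keeping a geodesic word $u=u_1\cdots u_p$ for the part read so far. Given the next letter $b$, we must find a geodesic word for $bu$. Put $y=1$ if $b$ is the inverse of a band generator, and $y=\delta$ otherwise. In both cases $x_0=b^{-1}y$ is simple, and
\[x_0^{-1}uy=y^{-1}(bu)y.\]
Since conjugation by $y$ permutes the letters, it suffices to find a geodesic word for $x_0^{-1}uy$.

For a vertex $(k,x)$ of $G(u)$, let $f(k,x)=|x^{-1}u_{k+1}\cdots u_p\,y|$. Every suffix of $u$ is geodesic. So Theorem~\ref{thm:formula} computes $f(k,x)$ in polynomial time, and by Theorem~\ref{thm:local} it is the least cost of a path from $(k,x)$ to $(p,y)$.

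Start at $(0,x_0)$. At any vertex other than $(p,y)$, some outgoing edge lowers $f$ by exactly its cost. There are at most $n(n-1)+1$ edges to try, and they can be listed by computing with permutations. Follow such an edge and repeat. Each step increases $k$ or decreases $f$, so we reach $(p,y)$ in at most $2p+1$ steps. The path spells a word of length $f(0,x_0)$, which is geodesic.

In all, the algorithm computes $O(n^2\ell^2)$ ranks of matrices of size $O(n\ell)$.
\end{proof}

\section{Extensions}\label{sec:extensions}

\subsection{Conjugacy Classes}

The least length in the conjugacy class of a braid is the least number of bands in a Bennequin surface for its closure. It too can be reached by simple steps.

\begin{theorem}\label{thm:conj}
If $g$ is not of least length in its conjugacy class, then $|x^{-1}gx|<|g|$ for some $x\in\NC_n$. Consequently, for each fixed $n$, a shortest word in the conjugacy class of a given word can be found in polynomial time.
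\end{theorem}

\begin{proof}
Let $w$ be a geodesic word for $g$, of length $\ell$, and assume that $|x^{-1}gx|\geq\ell$ for every simple $x$. Glue the two ends of $M$ to form the mapping torus $\widehat M$ of $g$. Then $S$ closes up to a surface $\widehat S$ with $-\chi(\widehat S)=\ell$.

Call a surface in $\widehat M$ \emph{admissible} if its boundary is a parallel copy of $\partial\widehat S$. The proof of Lemma~\ref{lem:read} turns an admissible surface $T$ disjoint from $\widehat S$ into a path from $(0,x)$ to $(\ell,x)$, for some simple $x$, of cost at most $-\chi(T)$. So $-\chi(T)\geq\ell$ for all such $T$. This replaces~\eqref{eq:hyp}.

A word of length $\ell'$ for a conjugate of $g$ gives a surface in $\widehat M$ with $-\chi=\ell'$. Like $\widehat S$, it meets the circle around each hole once and misses a vertical loop on the outer torus. These loops generate $H_1(\widehat M)$, so the two surfaces are homologous. Their boundaries are therefore parallel, and the new surface is admissible after an isotopy.

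Choose an admissible $T$ with $-\chi(T)$ least, and then with $\widehat S\cap T$ having the fewest circles. We repeat the proof of Theorem~\ref{thm:local}. Step~1 is unchanged. The height function of Step~2 exists up to an additive constant, because $H_1(\widehat M)$ is generated by loops in the boundary. In Step~3, take $Z$ to be the closure of $\{h\geq m\}$, where $m$ is the largest height of a quadrant. Now $Z$ may meet the boundary. On each boundary torus, however, the curves of $\widehat S$ and $T$ alternate and $h$ takes two consecutive values. So the exchange swaps all of these curves or none, and both new surfaces are admissible after being pushed off. As before, we conclude that $T$ is disjoint from $\widehat S$. Hence $\ell'\geq-\chi(T)\geq\ell$.

For the algorithm, try all simple conjugators, using Theorem~\ref{thm:main}, until none shortens the word.
\end{proof}

\subsection{Further Questions}

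The algorithm of Theorem~\ref{thm:conj} tries all Catalan many simple braids, and we have not shown that it can be made polynomial in $n$. The graph $G(w)$ makes sense for the dual braid monoid of any finite Coxeter group~\cite{Bes}, but our proofs use surfaces and apply only in type $A$. We do not know for which other types the criterion~\eqref{eq:test} holds.

\end{document}
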